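\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label=\textup{\roman*)},topsep=0mm,itemsep=0.5mm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{synopsis}[equation]{Synopsis}
\newtheorem{example}[equation]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Fp}{\mathbf F_p}
\newcommand{\A}{\mathbf A}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\hG}{\widehat G}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
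\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bsl}{\backslash}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bd}{\mathrm{bd}}
\newcommand{\M}{\mathrm M}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\DTM}{DTM}
\DeclareMathOperator{\MTM}{MTM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mod}{Mod}
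\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\BarC}{Bar}
\DeclareMathOperator{\Cobar}{Cobar}

\begin{document}

\title{The derived Satake equivalence for integral motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the motivic Satake equivalence of Richarz--Scholbach to the monoidal $\infty$-category of all integral motives with bounded support on $L^+G\bsl LG/L^+G$, over any Noetherian base of finite dimension. The dual side consists of coherent sheaves on a motivic stack of $\hG$-local systems on $\mathbf P^1$. We also determine the heart of the perverse homotopy $t$-structure. It is governed by the odd cotangent bundle of $\hG$, deformed by the symbol $\{-1\}$.
\end{abstract}

\maketitle
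\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and goals}
Let $G$ be a split reductive group. The geometric Satake equivalence \cite{MV} identifies perverse sheaves on the Hecke stack $\Hk=L^+G\bsl LG/L^+G$ with representations of the dual group $\hG$. Richarz and Scholbach \cite[Thms.~C, D]{RS} lifted it to motives. Over a base $S$ which satisfies the Beilinson--Soul\'e vanishing, they identify mixed Tate motives with rational coefficients on $\Hk_S$ with representations of a pro-unipotent extension of Deligne's modified dual group $\hG_1$. Cass, van den Hove and Scholbach \cite{CHS1} proved the analogue with integral coefficients.

Both theorems describe the heart of a $t$-structure on the Tate part of $\DM(\Hk_S)$. They do not determine the higher morphisms between objects of the heart, and for general $S$ the existence of the $t$-structure is open. The goal of this paper is to describe the stable category itself, together with its convolution product. We allow all motives, we invert no prime, and we assume no vanishing conjecture.

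For sheaves with coefficients of characteristic zero, such a description is due to Bezrukavnikov and Finkelberg \cite{BF}. In the form given in \cite[\S12]{AG}, the answer is the category of coherent sheaves on $\Omega\hg/\hG$, where $\Omega\hg=0\times_{\hg}0$ is the derived loop group of the Lie algebra $\hg$. For integral motives the Lie algebra has to be replaced, already for $G=\Gm$, because of the relation $\{x,x\}=\{-1,x\}$ in Milnor $K$-theory. Its place is taken by a formal scheme in the category of mixed Tate motives over $\Z$.

\subsection{Results}
We write $\DM$ for Spitzweck's category of Nisnevich motives with integral coefficients \cite{Spi}, and form $\hG$ over $\Z$. We normalize the convolution product $\star$ by adding a Tate twist when both factors are supported on odd components. This has the effect of replacing $\hG_1$ by $\hG\times\Gm$, and it can be undone, see Notation~\ref{half}.

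Let $E\in\DM(\Spec\Z)$ be the cohomological motive of $\Gm$. Then $\Pi=\Z\ot_E\Z$ is a Hopf algebra of mixed Tate motives, namely the ring of functions on the integral motivic fundamental group $\pi_1(\Gm,1)$. We consider the formal moduli problem
\[
\fX=\Hom\big(\pi_1(\Gm,1),\hG\big)
\]
of framed $\hG$-local systems on $\Gm$, see Definition~\ref{X.def}.
\medskip\\
{\bf Theorem A.} {\it The functor $\fX$ is representable by a mixed Tate formal scheme with an action of $\hG$. Its associated graded is the formal completion of $\hg(-1)$ at the origin.} (\ref{X.rep})
\medskip

The loop group $\Omega\fX$ is a finite derived group scheme in motives. The quotient
\[
\Omega\fX/\hG=B\hG\times_{\fX/\hG}B\hG
\]
plays the role of the stack of $\hG$-local systems on $\mathbf P^1=\A^1\cup_{\Gm}\A^1$. Let $\Coh(\Omega\fX/\hG;\DM(S))$ be the category of $\hG$-equivariant $\cO(\Omega\fX)$-modules in $\DM(S)$ which are built by finitely many cones and retracts from trivial modules $V\ot M$. Here $V$ is a representation of finite rank and $M\in\DM(S)$ is arbitrary. The group law of $\Omega\fX$ makes this category monoidal. On the other side, let $\DM(\Hk_S)^\bd$ consist of the motives supported on finitely many Schubert schemes. It contains all compact objects. Our main result is the following.
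\medskip\\
{\bf Theorem B.} {\it For every split reductive group $G$ and every Noetherian scheme $S$ of finite dimension, there is an equivalence of monoidal $\infty$-categories
\[
\DM\big(L^+G_S\bsl LG_S/L^+G_S\big)^\bd\;\simeq\;\Coh\big(\Omega\fX/\hG;\DM(S)\big).
\]
It sends the Satake motive of a representation $V$, tensored with $M\in\DM(S)$, to $V\ot M$.} (\ref{derived})
\medskip

In particular, the motive of morphisms between the Satake motives of $V$ and $V'$ is filtered with graded pieces $\RHom_{\hG}(V,V'\ot\Sym^n\hg)(-n)[-2n]$, see Corollary~\ref{homs}. The abelian equivalences of \cite{RS,CHS1} for $\Hk_S$ are obtained by passing to hearts (Theorem~\ref{hearts} i)). Their case $S=\Spec\Z$ is an input to our proof.

Unlike the motivic $t$-structure, the homotopy $t$-structure on $\DM(S)$ exists for every $S$. Its heart is the category of homotopy modules. Over a perfect field these are Rost's cycle modules \cite{Deg}. Gluing along the Schubert cells gives a perverse homotopy $t$-structure on all of $\DM(\Hk_S)$, whose heart is larger than the category of representations of $\hG$. Let $I\subset\cO(\hG)$ be the augmentation ideal, and write $X\{n\}=X(n)[n]$.
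\medskip\\
{\bf Theorem C.} {\it The heart of the perverse homotopy $t$-structure on $\DM(\Hk_S)$ is equivalent to the category of representations $X$ of $\hG$ in homotopy modules over $S$, equipped with an equivariant map $I\ot X\to X\{-1\}$, $f\mapsto\partial_f$, such that
\begin{equation}\label{relations}
\partial_f^2=0,\qquad \partial_{fg}=\{-1\}\,\partial_f\partial_g\qquad (f,g\in I).
\end{equation}
The equivalence is monoidal. If $f$ has coproduct $f\ot1+1\ot f+\sum f'\ot f''$, then $\partial_f$ acts on a tensor product by
\begin{equation}\label{coproduct}
\partial_f\ot1+1\ot\partial_f+\{-1\}\sum\partial_{f'}\ot\partial_{f''}.
\end{equation}} (\ref{hearts})
\medskip

If $\{-1\}=0$, for example after inverting $2$, these are the representations of the supergroup $\hG\ltimes\hg^*$ with $\hg^*$ odd. If instead we reduce modulo $2$ and invert $\{-1\}$, then \eqref{relations} and \eqref{coproduct} present the ring of functions on the Frobenius kernel of $\hG$.

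The proof goes as follows. The action on the Whittaker category gives a monoidal functor from Tate motives on $\Hk$ to representations of $\hG$, and hence a bialgebra $C$. We show that $C$ is finite. A finite connected Hopf algebra over a field which has the Euler characteristic of an exterior algebra is an exterior algebra, so Lusztig's formula in characteristic zero controls $C$ modulo every prime. A monodromy computation identifies the generators with $\hg$. Finally, the bar construction of $C$ is a mixed Tate motive over $\Z$. It therefore lives in an ordinary category, and this determines all higher coherences.

\subsection{Related and future work}
Besides \cite{CHS1}, our main input is the motivic Casselman--Shalika equivalence of \cite{CHS3}, which refines \cite{BGMRR}. The idea of approaching the derived Satake equivalence through the Whittaker category is taken from the theory of $D$-modules, see \cite{CR}. The use of monodromy to produce a point of $\hg$ goes back to \cite{Gai,AB}. Unipotent motivic nearby cycles are constructed by Koszul duality for $E$ in \cite{CHS2}, where it is observed that the non-formality of $E$ obstructs an integral logarithm of monodromy. The formal scheme $\fX$ lets us work without this logarithm.

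An early example of the derived equivalence over the integers is in \cite{Zhu1}. Other extensions of \cite{RS} treat ramified groups \cite{vdH} and Nori motives \cite{Pha}; they concern abelian categories. For derived categories in mixed characteristic see \cite{Ban,BC}. We do not treat non-split groups or the factorization structure. We also leave open the analogue for the stable motivic homotopy category.

\section{Motives on the Hecke stack}\label{sect.motives}

In this section we fix notation, state the results which we use, and estimate the stalks of Satake motives.

\begin{notation}
We fix a pinned split reductive group $G\supset B\supset T$ over $\Z$ of relative dimension $r$, with sum of positive roots $2\rho$. A \emph{lattice} is a representation of $\hG$ on a finite free $\Z$-module. The letters $V,V'$ denote lattices, and $V_\la$ is the Weyl module of highest weight $\la\in X_*(T)^+$. Categories are $\infty$-categories, and linear functors between presentable categories are understood to preserve colimits.
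\end{notation}

\subsection{Tate motives over the integers}
Let $\cT=\DTM(\Spec\Z)$ be the subcategory of $\DM(\Spec\Z)$ generated by the $\Z(n)$ under shifts and colimits. Put $H^{i,n}=\Hom(\Z,\Z(n)[i])$. Then $H^{0,0}=\Z$ and
\begin{equation}\label{vanishing}
H^{i,n}=0\quad\text{unless $(i,n)=(0,0)$ or $1\le i\le n$.}
\end{equation}
For $i\le0$ this is the Beilinson--Soul\'e vanishing, which is known for $\Z$. For $i>n$ it follows from the localization sequence, the corresponding vanishing for fields, and the surjectivity of $K^M_n(\Q)\to\bigoplus_pK^M_{n-1}(\Fp)$.

Let $\cR$ be the ind-completion of the bounded derived category of lattices, tensored over $\Z$ with $\cT$. It is a rigid symmetric monoidal category. We write $X_\nu\in\cT$ for the weight spaces of $X\in\cR$, and $\uHom$ for the $\cT$-valued Hom in a $\cT$-linear category. Thus $\uHom(V,V')=\RHom_{\hG}(V,V')$. This is represented by a bounded complex of finite free $\Z$-modules in degrees $\ge0$, and $\RHom_{\hG}(V_\la,\Z)$ is $\Z$ for $\la=0$ and zero otherwise \cite[II.4, II.B]{Jan}.

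By \eqref{vanishing}, there are no maps from $V(m)$ to shifts of $V'(n)$ for $m>n$. Hence every $X\in\cR$ has a functorial exhaustive filtration $\dots\to F^nX\to F^{n-1}X\to\cdots$ with graded pieces $(\gr_nX)(n)$, where $\gr_nX$ is a complex of representations. The functor $\gr$ is symmetric monoidal and preserves colimits. It is the reduction functor of \cite{ES}. We say that $X$ has \emph{twists $\le n$} if $F^{n+1}X=0$. This condition is stable under limits and colimits, and only $X=0$ satisfies it for all $n$.

An object of $\cR$ is \emph{flat} if it is a filtered colimit of finite iterated extensions of objects $V(n)$. This holds if its twists are bounded above and all $\gr_nX$ are lattices in degree $0$. We use the same terminology for other split reductive groups in place of $\hG$, including the trivial group.

\begin{lemma}\label{flat}
Flat objects form an ordinary symmetric monoidal category on which $\gr$ is faithful.
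\end{lemma}
\begin{proof}
By \eqref{vanishing}, the mapping complex from $V(m)$ to $V'(n)$ lies in cohomological degrees $\ge0$, and in degrees $\ge1$ if $m\ne n$. This gives the claim for finite extensions. These are compact, so the general case follows.
\end{proof}

Let $E=p_*\Z$ for $p\colon\Gm\to\Spec\Z$. It is a commutative algebra in $\cT$, augmented by the point $x=1$. We have $E=\Z\oplus\Z\{-1\}$, where the second summand is given by the class $\ell$ of the coordinate $x$. The Steinberg relation gives
\begin{equation}\label{steinberg}
\ell^2=\varepsilon\ell,\qquad\text{where }\varepsilon=\{-1\}\in H^{1,1},\quad 2\varepsilon=0.
\end{equation}

For a class $\mathcal X$ of objects and $k\ge0$, we denote by $\lan\mathcal X\ran^+_k$ the class of finite iterated extensions of objects $X(n)[i]$ with $X\in\mathcal X$ and $i\ge n\ge k$. We define $\lan\mathcal X\ran^-_k$ in the same way using $X(-n)[-i]$. For a compact object of $\cT$, membership in $\lan\Z\ran^\pm_k$ can be read off from $\gr$. In particular it passes to direct summands.

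\begin{lemma}\label{group.motive}
Let $L\supset T$ be a Levi subgroup of $G$, and regard its homological motive $\M(L)$ as an algebra in $\cT$.
\begin{enumerate}
\item The fiber of $\M(L)\to\Z$ lies in $\lan\Z\ran_1^+$, and $H^{-1}(\gr_1\M(L))=\pi_1(L)$ as a quotient of $H^{-1}(\gr_1\M(T))=X_*(T)$.
\item If an $\M(L)$-module or bimodule is compact in $\cT$, then $F^\bullet$ filters it with trivial modules as graded pieces.
\item An $\M(L)$-module $N$ in a $\cT$-linear category lies in $\lan N_L\ran^+_0$ and in $\lan N^L\ran^-_0$. Here the coinvariants $N_L$ and the invariants $N^L$ are regarded as trivial modules.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Gysin triangles, $\M(L)$ is an iterated extension of objects $\M(T)(c)[2c]$, one for each Bruhat cell, where $c$ is the codimension of the cell. Thus $\gr_1\M(L)$ is a complex with two terms. Its differential is dual to the map sending a unit on the big cell to its divisor, so its image in $X_*(T)$ is the coroot lattice. This proves i). As $F^0\M(L)=\M(L)$, the filtration of a module is by submodules, and the action on the graded pieces factors through $\gr_0\M(L)=\Z$. This proves ii). For iii), apply ii) to the bimodule $\M(L)$, and use $N=\M(L)\ot_{\M(L)}N=\Hom_{\M(L)}(\M(L),N)$.
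\end{proof}

\subsection{Stratified Tate motives}
As in \cite{RS,CHS1}, motives on $\Hk$ are $L^+G$-equivariant motives on the affine Grassmannian $\Gr$, defined by the bar construction. Until \S\ref{sect.base} the base is $\Spec\Z$.

We use the standard formalism of convolution, see \cite[Ch.~9, \S4]{GR}, \cite[\S8]{Zhu2} and \cite[App.~A]{RS}. The stack $\Hk$ is a groupoid over $BL^+G$ with ind-proper structure maps. Hence $\DM(\Hk)$ is a monoidal category which acts from the right on equivariant motives on $\Gr$. The same applies to the Beilinson--Drinfeld versions. By base change, the following operations are monoidal: exterior products, pullback along cartesian maps of groupoids, and pushforward from closed subgroupoids with the same objects.

\begin{notation}\label{half}
Adjoin to $\cT$ a square root $\Z(\frac12)$ of $\Z(1)$, on whose square the symmetry acts by $-1$. Formally, this is a base change from $\Z$-graded to $\frac12\Z$-graded complexes. Each of our categories of motives is a sum $\mathcal A^{\rm even}\oplus\mathcal A^{\rm odd}$ according to the parity of $\lan2\rho,\la\ran$. We always replace it by the equivalent category $\mathcal A^{\rm even}\oplus\mathcal A^{\rm odd}(\frac12)$. This twists the convolution of two odd objects by $(1)$, and it incorporates the usual sign change in the commutativity constraint. All functors below preserve parity. So the statements for the unmodified product follow by twisting the odd parts back on both sides.
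\end{notation}

Let $\cD\subset\DM(\Hk)$ be the monoidal subcategory of stratified Tate motives. It is glued from the Tate motives on the strata $\iota_\la\colon L^+G\bsl\Gr^\la\to\Hk$. The stabilizer of $t^\la$ is an extension of a Levi subgroup $L_\la$ by a split pro-unipotent group. By homotopy invariance and the Barr--Beck theorem, pullback to $t^\la$ identifies Tate motives on the stratum with $\M(L_\la)$-modules in $\cT$. We normalize this so that the trivial module $\Z$ corresponds to $\Z(\lan\rho,\la\ran)[\lan2\rho,\la\ran]$ on $\Gr^\la$. Write $\cF^*_\la,\cF^!_\la\in\cT$ for the objects underlying $\iota^*_\la\cF$ and $\iota_\la^!\cF$, and put
\[
\Delta_\la=\iota_{\la!}\Z,\qquad\nabla_\la=\iota_{\la*}\Z,\qquad P_\la=\iota_{\la!}\M(L_\la).
\]
We have $\uHom(P_\la,\cF)=\cF_\la^!$, so the $P_\la(n)$ are compact generators of $\cD$. The unit is $\delta=\Delta_0$.

\begin{synopsis}\label{inputs}
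We use the following results, stated in the normalization of Notation~\ref{half}.
\begin{enumerate}
\item \cite[Thm.~1.3]{CHS1} The heart of the perverse motivic $t$-structure on $\cD$, with the commutativity constraint given by fusion, is equivalent to $\Rep_{\hG}(\MTM(\Spec\Z))$. Restricting to lattices and extending linearly gives a $\cT$-linear monoidal functor $\cS\colon\cR\to\cD$.

\item \cite[Thm.~1.2, \S5]{CHS1} Let $\CT_\nu\colon\cD\to\cT$ be cohomology with compact support on the semi-infinite orbit $S_\nu$, twisted by $(\lan\rho,\nu\ran)[\lan2\rho,\nu\ran]$. It is also computed by $!$-restriction and $*$-pushforward for the opposite orbit. The functor $\CT=\bigoplus_\nu\CT_\nu$ is $t$-exact and corresponds under i) to the forgetful functor. The scheme $S_\nu\cap\Gr^\la$ has a filtrable decomposition into cells $\A^m\times\Gm^n$ with $m+n\le\lan\rho,\la+\nu\ran$.

\item \cite[Thm.~1.6]{CHS3} Let $\cW$ be the category of ($\hat\rho$-twisted) exponential Tate motives on $\Gr$. It is the quotient of $\DTM((\cU_0\rtimes\Gm)\bsl\Gr)$ by $\DTM((\cU\rtimes\Gm)\bsl\Gr)$, where $\cU$ is a conjugate of the pro-unipotent radical of the Iwahori group and $\cU_0$ is the kernel of a generic character. It is a right $\cD$-module. There is an object $W_0$, supported on a $\cU\rtimes\Gm$-stable closed subscheme $Z\subset\Gr$ of finite type, such that
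\[
\cR\to\cW,\qquad X\mapsto W_0\star\cS(X)
\]
is an equivalence.
\end{enumerate}
Tori are excluded in \cite{CHS3}. For them, iii) holds trivially with $\cW=\DTM(\Gr)$ and $W_0=\delta$.
\end{synopsis}

\subsection{Estimates for stalks}
We write $\Delta$, $\nabla$ and $\cS$ also for the classes of all $\Delta_\la$, all $\nabla_\la$ and all $\cS(V)$.

\begin{proposition}\label{estimate}
For $\cF\in\cD$ with bounded support and $k\ge0$, the following are equivalent:
\[
\textup{a) }\cF^*_\la\in\lan\Z\ran_k^+\text{ for all }\la,\qquad
\textup{b) }\cF\in\lan\Delta\ran^+_k,\qquad
\textup{c) }\CT(\cF)\in\lan\Z\ran^+_k,\qquad
\textup{d) }\cF\in\lan\cS\ran^+_k.
\]
The same holds with $\cF^!_\la$, $\nabla$ and $\lan-\ran^-_k$ instead. Moreover, there is a map $\Delta_\la\to\cS(V_\la)$ whose fiber lies in $\lan\cS(V_\mu):\mu<\la\ran^+_1$.
\end{proposition}
\begin{proof}
Conditions a) and b) are equivalent by localization and Lemma~\ref{group.motive} ii). A cell $\A^m\times\Gm^n$ in $S_\nu\cap\Gr^\la$ contributes $\M(\Gm^n)(c)[2c]$ to $\CT_\nu(\Delta_\la)$, where $c=\lan\rho,\la+\nu\ran-m-n\ge0$. Therefore there is a fiber sequence
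\begin{equation}\label{CT.standard}
F^1\CT(\Delta_\la)\to\CT(\Delta_\la)\to\Z^N\qquad\text{with } F^1\CT(\Delta_\la)\in\lan\Z\ran_1^+.
\end{equation}
So b) implies c). Clearly d) implies c).

Assume c), and let $\la$ be maximal in the support of $\cF$. Then $S_\la$ meets the support in the affine space $S_\la\cap\Gr^\la$, so $\cF_\la^*=\CT_\la(\cF)$ lies in $\lan\Z\ran_k^+$. Thus $\iota_{\la!}\iota_\la^*\cF$ satisfies b), and its cofiber in $\cF$ satisfies c). Induction on the support gives b).

The first term in \eqref{CT.standard} lies in negative degrees for the motivic $t$-structure. By the exactness of $\CT$, the second map is therefore $\CT$ applied to $\Delta_\la\to{}^{\rm p}H^0\Delta_\la$. In particular ${}^{\rm p}H^0\Delta_\la=\cS(V)$ for a lattice $V$, and $V=V_\la$ by Betti realization and \cite[Prop.~13.1]{MV}. The fiber of $\Delta_\la\to\cS(V_\la)$ is supported on the boundary. It satisfies c), hence b), with $k=1$. Induction on $\la$ gives the last claim, and shows that b) implies d).

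Computed with the opposite orbits, $\CT(\nabla_\la)$ is dual to an object as in \eqref{CT.standard}. So the same proof with all arrows reversed gives the second set of equivalences.
\end{proof}

\subsection{Changing the base scheme}\label{sect.base}
Let $\cC$ be a presentably symmetric monoidal $\cT$-algebra, for example $\DM(S)$. Put $\cD(\cC)=\cD\ot_\cT\cC$ and $\cR(\cC)=\cR\ot_\cT\cC$. The category $\cD(\cC)$ is glued from the categories of $\M(L_\la)$-modules in $\cC$. By Lemma~\ref{group.motive} iii) and Proposition~\ref{estimate}, its subcategory $\cD(\cC)^\bd$ of objects with bounded support is the thick subcategory generated by the $\cS(V)\ot M$ with $M\in\cC$.

\begin{lemma}\label{base.change}
If $S$ is Noetherian of finite dimension, the monoidal functor $\boxtimes\colon\cD(\DM(S))\to\DM(\Hk_S)$ is an equivalence.
\end{lemma}
\begin{proof}
By the Barr--Beck theorem, arbitrary motives on a stratum of $\Hk_S$ are $\M(L_\la)$-modules in $\DM(S)$. So both sides are generated by the $P_\la\ot M$, and it suffices to show $\cF_\la^!\ot M\simeq(\cF\boxtimes M)^!_\la$ for $\cF\in\cD$. The twists of the $\nabla_\mu$ generate $\cD$. Thus we need that $\iota_{\mu*}\Z\boxtimes M\to\iota_{\mu*}M$ is an isomorphism.

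We argue as in \cite[\S2.4]{RS}. By smooth base change and localization, we may replace $\iota_\mu$ by the inclusion $\iota_w$ of an Iwahori orbit in the affine flag variety. If $w$ has length zero, $\iota_w$ is a closed immersion. Otherwise write $w=vs>v$ for a simple reflection $s$, with associated $\mathbf P^1$-bundle $\pi_s$. Then $\iota_{w*}M$ is, up to twist and shift, the cofiber of $\iota_{v*}M\to\pi_s^!\pi_{s!}\iota_{v*}M$. As $\pi_s$ is smooth and proper, we conclude by induction on the length.
\end{proof}

\section{Fusion and the Whittaker functor}\label{sect.fusion}

In this section we construct a family of commutativity constraints parametrized by $\Gm$. Its value at $1$ makes the Whittaker functor monoidal, and its variation is the monodromy.

\subsection{Fusion over the punctured line}

\begin{proposition}\label{fusion}
There is a $\cT$-linear monoidal functor $\Psi\colon\cD\ot_\cT\cD\to\Mod_E(\cD)$ whose restriction to either factor is the monoidal functor $E\ot-$. If $\cG$ and $\cF$ lie in the image of $\cS$, the resulting isomorphism
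\[
c_{\cG,\cF}\colon E\ot(\cG\star\cF)\simeq\Psi(\cG,\cF)\simeq E\ot(\cF\star\cG)
\]
is induced by the symmetry of $\cR$.
\end{proposition}
\begin{proof}
Let $\Hk_{x,0}$ be the Hecke groupoid over $\A^1$ with one leg at the moving point $x$ and one at $0$. Let $i$ be the inclusion of its fiber $\Hk$ at $x=0$. Let $j$ be the inclusion of the complement $\Hk\times\Hk\times\Gm$.

The modifications which are trivial away from $0$ form a closed subgroupoid. By Beauville--Laszlo gluing, its restriction map to $\Hk$ is cartesian. Pulling back and pushing forward gives a monoidal functor $h_0\colon\cD\to\DM(\Hk_{x,0})$. Using the coordinate $t-x$ we similarly get $h_x$. As monoidal functors, $i^*h_x$ and $i^*h_0$ are the identity, while $j^*h_x$ and $j^*h_0$ are the restrictions of
\[
\boxtimes\colon\cD\ot_\cT\cD\to\DM(\Hk\times\Hk\times\Gm)
\]
to the two factors.

The functor $j_*$ is lax monoidal. On $\A^1$ we have $i^*j_*\Z=E$ as commutative algebras. Hence $i^*j_*$ is a lax monoidal functor to $E$-modules, and there is a monoidal transformation
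\begin{equation}\label{ula}
E\ot i^*\mathcal H\to i^*j_*j^*\mathcal H.
\end{equation}
Suppose that $\mathcal H$ is a convolution of objects of the form $h_x\cG$ and $h_0\cF$. Its underlying non-equivariant motive is then a proper pushforward of a twisted exterior product. Locally in the smooth topology, this product is a constant family over $\A^1$. So \eqref{ula} is an isomorphism by purity and by smooth and proper base change.

Put $\Psi=i^*j_*\circ\boxtimes$. The objects $\cG\ot\cF$ generate the source, and $\cG\boxtimes\cF=j^*(h_x\cG\star h_0\cF)$. So \eqref{ula} shows that $\Psi$ is monoidal, takes values in $\Mod_E(\cD)$, and has the stated restrictions.

Let $\cG,\cF$ be the Satake motives of lattices. By the definition of fusion, the flip over $\Gm$ extends to an isomorphism $h_x\cG\star h_0\cF\simeq h_0\cF\star h_x\cG$ whose fiber at $0$ is the commutativity constraint. This gives the last claim for lattices. It follows in general, since transformations between linear functors on $\cR$ are determined by their restrictions to lattices, where the mapping spaces in question are discrete.
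\end{proof}

\subsection{The Whittaker functor}
Let $b_{\cG,\cF}\colon\cG\star\cF\simeq\cF\star\cG$ be the specialization of $c_{\cG,\cF}$ along $E\to\Z$. We identify $\cW=\cR$ by Synopsis~\ref{inputs} iii), and define
\[
\Phi\colon\cD\to\cR,\qquad\cF\mapsto W_0\star\cF.
\]

\begin{proposition}\label{whittaker}
The functor $\Phi$ is $\cT$-linear and monoidal, and $\cD$ acts on $\cW$ through $\Phi$. We have $\Phi\cS\simeq\id$ as monoidal functors, and $\Phi(b_{\cS(X),\cF})$ is the symmetry of $X\ot\Phi(\cF)$.
\end{proposition}
\begin{proof}
Restrict $\Psi$ along $\cS$ in the first variable. This makes $\Mod_E(\cW)$ a right module over $\cR\ot_\cT\cD$. After specializing along $E\to\Z$, so is $\cW$, and each factor acts in the given way. As $\cW$ is free of rank one over $\cR$, the action of $\cD$ amounts to a monoidal functor $\cD\to\End_\cR(\cR)=\cR$. Its underlying functor is $\Phi$.

The $\cR$-linear structure on $-\star\cF$ is given by the $b_{\cS(X),\cF}$. For $\cF=\cS(Y)$ it is the standard structure on $-\ot Y$, by Proposition~\ref{fusion}. This identifies the monoidal functors $\Phi\cS$ and $\id$ on the ordinary category of lattices, hence on $\cR$. The last claim expresses that $-\star\cF\simeq-\ot\Phi(\cF)$ is $\cR$-linear.
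\end{proof}

The \emph{monodromy} is the $E$-linear automorphism
\[
\beta_{V,\cF}=\Phi\big(b^{-1}_{\cS(V),\cF}\circ c_{\cS(V),\cF}\big)\quad\text{of}\quad E\ot V\ot\Phi(\cF).
\]
It is natural in $V$ and $\cF$, and specializes to the identity at $x=1$. Since $\Psi$ is monoidal, $c$ satisfies the two hexagon identities. Together with the two propositions above, this gives
\begin{equation}\label{hexagons}
\beta_{V\ot V',\cF}=\beta_{V,\cF}\,\beta_{V',\cF},\qquad
\beta_{V,\cF\star\cG}=\beta_{V,\cG}\,\beta_{V,\cF},\qquad
\beta_{V,\cS(X)}=\id.
\end{equation}

\begin{lemma}\label{top}
Let $\la,\mu$ be dominant. There is an isomorphism $(V_\mu\ot\Phi(P_\la))_{\la+\mu}\simeq\M(L_\la)$ under which $\beta_{V_\mu,P_\la}$ becomes translation by $\mu(x)^{\pm1}\in L_\la(\Gm)$.
\end{lemma}
\begin{proof}
Put $\nu=\la+\mu$. We first show that $\Phi(\cG)_\nu\simeq\cG^*_\nu$, naturally in $\cG$ supported on $\Gr^{\le\nu}$. By Proposition~\ref{estimate}, the functor $\Phi(-)_\nu$ kills objects supported on the boundary. It is therefore $N\ot_{\M(L_\nu)}\iota_\nu^*(-)$ for the right module $N=\Phi(P_\nu)_\nu$. The coinvariants of $N$ are $\Phi(\Delta_\nu)_\nu=\Z$, and the fiber of $N\to\Z$ lies in $\lan\Z\ran^+_1$. By \eqref{vanishing} this map has a section in $\cT$. The induced map $\M(L_\nu)\to N$ is an isomorphism on coinvariants, hence an isomorphism by Lemma~\ref{group.motive} iii).

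It remains to compute the stalk of $c_{\cG,\cF}$ at $t^\nu$ for $\cG=\cS(V_\mu)$ and $\cF=P_\la$. We restrict to the section $s=(t-x)^\mu t^\la$ of $\Hk_{x,0}$, which is compatible with \eqref{ula}. On the supports, both convolution maps are isomorphisms over $s$. The two factorizations
\[
s=(t-x)^\mu\cdot t^\la=t^\la\cdot(t-x)^\mu
\]
therefore identify $s^*(h_x\cG\star h_0\cF)$ and $s^*(h_0\cF\star h_x\cG)$ with the constant family $\cG^*_\mu\ot\cF^*_\la$ over $\A^1$.

Over $\Gm$, the element $(t-x)^\mu$ lies in the positive loop group at $0$. In the first identification it is absorbed by the left equivariance of $\cF$, and in the second by the right equivariance. So on $\cF^*_\la$ the two differ by the action of $(t-x)^{\pm\mu}$, regarded as an element of the stabilizer of $t^\la$. Its image in $L_\la$ is $\mu(-x)^{\pm1}$. The analogous action on $\cG_\mu^*=\Z$ is trivial. Dividing by the value at $x=1$ gives the claim.
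\end{proof}

\section{The bialgebra of the Whittaker functor}\label{sect.bialgebra}

In this section we show that $\Phi$ is controlled by a finite bialgebra, and we compute its associated graded.

\subsection{Finiteness and descent}
By Proposition~\ref{estimate}, the $\Phi(P_\la)$ are compact. So the right adjoint $\Phi^R$ preserves colimits. It is lax monoidal, and it is $\cR$-linear on both sides because $\cR$ is rigid. Put
\[
Q=\Phi^R(\Z),\qquad C=\Phi(Q).
\]
These are algebras, and the counit is an augmentation $e\colon C\to\Z$. We have $\Phi^R(X)=Q\star\cS(X)$ and $\Phi\Phi^R(X)=C\ot X$. The unit of the adjunction gives coactions $\gamma_\cF\colon\Phi(\cF)\to C\ot\Phi(\cF)$.

The isomorphism $\cS(X)\star Q\simeq\Phi^R(X)\simeq Q\star\cS(X)$ is $b_{\cS(X),Q}$, as one checks by adjunction and Proposition~\ref{whittaker}. Hence
\begin{equation}\label{half.braiding}
X\ot C\simeq\Phi\Phi^R(X)\simeq C\ot X\quad\text{is the symmetry of }\cR.
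\end{equation}
It follows that $\gamma_{\cF\star\cG}$ is the product of $\gamma_\cF$ and $\gamma_\cG$. In particular $\gamma_Q$ makes $C$ a bialgebra in the homotopy category of $\cR$. Higher coherences are treated in \S\ref{sect.dual}.

\begin{lemma}\label{finite}
The cofiber $\overline Q$ of $\delta\to Q$ lies in $\lan\cS\ran_1^-$. In particular $C$ is compact, has twists $\le0$, and $\gr_0C=\Z$.
\end{lemma}
\begin{proof}
We have $Q^!_\la=\uHom_\cW(W_0\star P_\la,W_0)$. The $*$-restriction of $W_0\star P_\la$ to $Z$ vanishes unless $\la$ is the relative position of two points of $Z$. The adjunction between restriction to $Z$ and pushforward descends to the quotient $\cW$. So $Q_\la^!=0$ for almost all $\la$, that is, $Q$ has bounded support.

By Lemma~\ref{group.motive} and Proposition~\ref{estimate}, the fiber of $P_\la\to\cS(V_\la)$ lies in $\lan\cS\ran^+_1$. Hence the cofiber of $\RHom_{\hG}(V_\la,\Z)\to Q^!_\la$ lies in $\lan\Z\ran^-_1$. This map is $\delta^!_\la\to Q_\la^!$, and we conclude by Proposition~\ref{estimate}.
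\end{proof}

\begin{proposition}\label{descent}
For $\cC$ as in \S\ref{sect.base}, the functor from $\cD(\cC)^\bd$ to $\Phi\Phi^R$-comodules in $\cR(\cC)$ is fully faithful.
\end{proposition}
\begin{proof}
It suffices to show that $\cG=\cS(V)\ot M$ is the totalization of $(\Phi^R\Phi)^{\bullet+1}\cG$. The natural map $Q\star\cF\to\Phi^R\Phi(\cF)$ is an isomorphism, since this holds on the image of $\cS$. So the fibers of the maps from $\cG$ to the partial totalizations form the tower $(\overline Q[-1])^{\star m}\star\cG$.

Its $!$-stalk at $\la$ is $N_m\ot M$ for a tower $(N_m)$ in $\cT$. By Lemma~\ref{finite} and Proposition~\ref{estimate}, we have $N_m\in\lan\Z\ran^-_0[-m]$. By \eqref{vanishing} it follows that $\Hom(N_m,\Z(n)[i])=0$ for $m>n-i$. Each $N_m$ is a finite extension of objects $\Z(n)[i]$, so $N_{m'}\to N_m$ is zero for $m'\gg m$. This remains true after tensoring with $M$. Thus the limit of the tower vanishes.
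\end{proof}

\subsection{The associated graded}
Let $q=[\Z(-1)]$. The Grothendieck ring of compact objects of $\cR$ is $R(\hG)[q^{\pm1}]$, where $R(\hG)$ is the character ring.

\begin{lemma}\label{euler}
We have $[C]=\sum_n(-q)^n[\Lambda^n\hg]$.
\end{lemma}
\begin{proof}
Put $\sigma=\sum_nq^n[\Sym^n\hg]$ and $\pi=\prod_i(1-q^{d_i})$, where the $d_i$ are the degrees of the Weyl group. Then $\pi=[\M(G)^\vee]$ by the Bruhat decomposition. The class of $\cS(V_\la)^!_0$ can be computed in the $\Q_l$-adic realization. By \cite{Lus,Kat} it is the $q$-analogue $m_\la^0(q)$ of the multiplicity of the weight zero. By \cite{Hes} we have $\sum_\la m^0_\la(q)[V_\la]=\pi\sigma$. Hence
\[
[\cS(X)^!_0]=\pi\cdot\big([X]\sigma:1\big)
\]
for compact $X$, where $(-:1)$ is the coefficient of the trivial character.

By Lemma~\ref{finite}, the $!$-stalks of $\Phi^R(V)=Q\star\cS(V)$ and of $\cS(C\ot V)$ have the same classes. On the other hand, $\Phi^R(V)^!_0=\uHom(\Phi(P_0),V)$ has class $\pi\cdot([V]:1)$. So $([C]\sigma[V]:1)=([V]:1)$ for all $V$. This means $[C]\sigma=1$.
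\end{proof}

\begin{lemma}\label{hopf}
Let $H=\bigoplus_{n\ge0}H_n$ be a finite-dimensional graded bialgebra over a field $k$ with $H_0=k$. Suppose that it has a second grading, the degree, which determines the signs and the Euler characteristics. If $\sum_n\chi(H_n)q^n=(1-q)^r$, then $H_1$ is odd of dimension $r$ and $H=\Lambda(H_1)$.
\end{lemma}
\begin{proof}
A finite connected graded Hopf algebra is a Poincar\'e algebra \cite[Ch.~12]{Mar}. We apply this to the grading by $Nn+\deg$ for a large even $N$. So the socle of $H$ is a line. Thus the last nonzero $H_n$ is a line, and it occurs for $n=r$.

As $\chi(H_1)=-r$, there are linearly independent homogeneous odd elements $x_1,\dots,x_r\in H_1$. They are primitive. A product of linearly independent homogeneous primitive elements is nonzero, since its iterated reduced coproduct is their signed symmetrization. So $\omega=x_1\cdots x_r\ne0$. As $H_n=0$ for $n>r$, it also follows that the $x_i$ span all primitive elements. In particular they span $H_1$, and the primitive elements $x_i^2$ and $x_ix_j+x_jx_i$ vanish. Hence the $x_i$ generate an exterior algebra $\Lambda\subset H$.

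Suppose that $y\in H_n\setminus\Lambda$ is homogeneous with $n$ minimal. The component of the coproduct of $\omega y$ in $H_r\ot(H_n/\Lambda_n)$ is $\omega\ot y\ne0$. This contradicts $H_{r+n}=0$.
\end{proof}

To identify the generators we use the monodromy. Define
\[
u_V\colon V\ot C\xrightarrow{\ \beta_{V,Q}\ }E\ot V\ot C\xrightarrow{\ e\ }E\ot V.
\]
Naturality of $\beta$ along $\cF\to Q\star\cS(\Phi\cF)$, together with \eqref{hexagons}, gives
\begin{equation}\label{universal}
\beta_{V,\cF}=(u_V\ot\id)\circ(\id\ot\gamma_\cF).
\end{equation}
Again by \eqref{hexagons}, $u_V$ defines an $E$-linear right action of $C$ on $E\ot V$, and $u_{V\ot V'}$ is the product of $u_{V'}$ and $u_V$ formed with the coproduct of $C$.

\begin{theorem}\label{graded}
We have $\gr_{-n}C\simeq\Lambda^n\hg[-n]$, compatibly with the bialgebra structures and the $\hG$-actions. For $y\in\hg$, the map $\gr u_V$ sends $v\ot y$ to $\ell\ot yv$.
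\end{theorem}
\begin{proof}
\emph{First step.} By Lemmas~\ref{finite} and \ref{euler}, we can apply Lemma~\ref{hopf} to $H^*(\gr C\ot\Fp)$ for every prime $p$. In particular the cohomology of $\gr_{-n}C\ot\Fp$ lies in degrees congruent to $n$ modulo $2$. Hence $H^*(\gr C)$ is free over $\Z$. It is the exterior algebra on $H^*(\gr_{-1}C)$, since this holds modulo every $p$. Moreover $H^*(\gr_{-1}C)$ has the character of $\hg$.

An element $y\in H^1(\gr_{-1}C)$ is primitive. So the formula $\gr u_V(v\ot y)=\ell\ot\theta(y)v$ defines a tensor derivation of the forgetful functor on lattices, that is, an element $\theta(y)\in\hg$. The map $\theta$ is $\hG$-equivariant. It suffices to show that its dual
\[
\theta^*\colon\hg^*\to\mathfrak m:=H^1(\gr_{-1}C)^*
\]
is an isomorphism, because $\gr_{-1}C$ then has no other cohomology. Note that the weight multiplicities of $\mathfrak m$ are at most those of $\hg^*$.

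\emph{Second step.} Through $\gamma_{P_\la}$, the lattice $\mathfrak m$ acts equivariantly on $N^\la=H^*(\gr\Phi(P_\la))$. Let $(y_i)$ be a weight basis of $\hg$ with dual basis $(y^i)$. By \eqref{universal}, the coefficient of $\ell$ in $\gr\beta_{V_\mu,P_\la}$ is $\sum_iy_i\ot\theta^*(y^i)$.

The weights of $N^\la$ are $\le\la$. So on the weight space of weight $\la+\mu$ in $V_\mu\ot N^\la$, all terms with $y_i$ a root vector vanish. What remains is $\id\ot\theta^*(\mu)$, where $\mu\in X_*(T)=(\hg^*)_0$. Lemma~\ref{top} now gives, for dominant $\la$ and $\mu$:
\begin{itemize}
\item[$(*)$] The operator $\theta^*(\mu)$ on $(N^\la)_\la$ is conjugate to multiplication by $\pm[\mu]\in\pi_1(L_\la)$ on $H^*(\gr\M(L_\la))$.
\end{itemize}

\emph{Third step.} Take $\la$ regular, so that $\pi_1(L_\la)=X_*(T)$. By $(*)$, if $\theta^*(\mu)\in p\mathfrak m$ then $\mu\in pX_*(T)$. Every class modulo $p$ has a dominant representative. So $\theta^*$ is injective modulo every $p$ in weight zero, and it is therefore an isomorphism in weight zero.

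Let $\alpha\in X_*(T)$ be a root of $\hG$. Using the Weyl group, we may assume that it is dominant. Let $\xi$ and $y$ be generators of $(\hg^*)_\alpha$ and $\hg_{-\alpha}$. Then $y\cdot\xi=\pm\alpha$, so $\theta^*(\xi)\ne0$. Write $\theta^*(\xi)=m\eta$ with $m>0$ and $\eta$ a generator of $\mathfrak m_\alpha$. By the case of weight zero, $\mu=\alpha/m$ lies in $X_*(T)$ and $\theta^*(\mu)=\pm y\cdot\eta$. Now $N^0$ has only the weight zero. So $y$ and $\eta$ act on it by zero, and so does $y\cdot\eta$. By $(*)$ we get $[\mu]=0$ in $\pi_1(G)$. As $\alpha$ is primitive in the coroot lattice of $G$, this forces $m=1$.
\end{proof}

\begin{corollary}\label{homs}
The Tate motive $\uHom(\cS(V),\cS(V'))$ has twists $\le0$, and
\[
\gr_{-n}\uHom\big(\cS(V),\cS(V')\big)\simeq\RHom_{\hG}(V,V'\ot\Sym^n\hg)[-2n].
\]
\end{corollary}
\begin{proof}
By Proposition~\ref{descent}, it is the totalization of $\uHom(V,C^{\ot\bullet}\ot V')$. The $m$-th normalized term has twists $\le-m$, so $\gr$ commutes with this totalization. The cobar complex of the coalgebra $\Lambda\hg$ computes its Koszul dual $\Sym\hg$.
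\end{proof}

\section{The dual side}\label{sect.dual}

In this section we construct $\fX$ and prove Theorems A and B.

\subsection{Local systems on the punctured line}
For an augmented algebra $A$, the bar construction $\BarC(A)=\Z\ot_A\Z$ is a coaugmented coalgebra. Put
\[
\Pi=\BarC(E)\in\cT,\qquad U=\BarC(C)\in\cR.
\]
Both $\gr E$ and $\gr C$ are exterior algebras on generators of twist $-1$ and degree $1$. So $\Pi$ is a flat commutative Hopf algebra, and $\gr\Pi=\bigoplus_n\Z z^{[n]}$ is the divided power algebra on one generator. Likewise $U$ is flat, and $\gr U=\bigoplus_n\Gamma^n\hg$ is the coalgebra of symmetric tensors. By Lemma~\ref{flat}, $U$ is cocommutative.

We describe formal schemes by their coalgebras of distributions.

\begin{definition}\label{X.def}
A \emph{mixed Tate formal scheme} is a flat cocommutative coalgebra $K\in\cT$ with twists $\le0$ and $\gr_0K=\Z$. We let $\fX(K)$ be the set of families of maps $a_V\colon V\ot K\to\Pi\ot V$ in $\cT$, natural in the lattice $V$, such that:
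\begin{enumerate}
\item the induced $K$-colinear map $V\ot K\to\Pi\ot V\ot K$ is a coaction of $\Pi$;
\item $a_\Z$ is the composite $K\to\Z\to\Pi$, and $a_{V\ot V'}$ is the product of $a_V$ and $a_{V'}$, formed with the coproduct of $K$ and the product of $\Pi$.
\end{enumerate}
In Tannakian terms, this is a family of homomorphisms $\Spec\Pi\to\hG$ parametrized by $K$.
\end{definition}

\begin{theorem}\label{X.rep}
The functor $\fX$ is represented by $U$. The $\hG$-action on $U$ is the unique one which lifts the adjoint action on $\gr U=\bigoplus_n\Gamma^n\hg$.
\end{theorem}
\begin{proof}
The uniqueness of the action follows from Lemma~\ref{flat}.

\emph{The graded problem.} A coaction of $\gr\Pi$ has the form $\sum_nz^{[n]}\ot N^n$ for an operator $N$ which raises the twist by one. A colinear operator $N$ on $V\ot\gr K$ is determined by its component $V\ot\gr_{-1}K\to V$. Condition ii) says that $N$ acts on tensor products by the Leibniz rule. So graded families correspond to linear maps $\gr_{-1}K\to\hg$, or equivalently to maps of graded coalgebras $\gr K\to\bigoplus_n\Gamma^n\hg$.

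\emph{The universal family.} Recall that $\Mod_E(\cW)$ is a module over $\cR\ot_\cT\cD$. The action of $V$ thus gives a $\cD$-linear functor
\[
\cW\to\Mod_E(\cW),\qquad X\mapsto E\ot X\ot V.
\]
It preserves right $Q$-modules, which by Proposition~\ref{whittaker} are the same as right $C$-modules. Apply it to the trivial module $\Z$. We obtain an $(E,C)$-bimodule structure on $M_V=E\ot V$ whose action map is $u_V$. By the construction of $\Phi$, the $C$-module $\Z\ot_EM_V$ is $V$ with the trivial action. Therefore
\[
\Z\ot_EM_V\ot_C\Z\simeq V\ot U
\]
carries a $U$-colinear coaction of $\Pi$. Composing it with the counit of $U$ defines $a_V$.

We compute its graded part in twist $-1$ in the two-sided bar complex. By Theorem~\ref{graded}, the class $v\ot y$ with $y\in\hg$ is represented by the cycle $v[y]\pm[\ell]\,yv$, with a universal sign. So $\gr a$ is the graded family attached to $\pm\id\colon\hg\to\hg$, and it is universal. Naturality and conditions i), ii) are equalities of maps between flat objects. By Lemma~\ref{flat} they hold for $a$, so $a\in\fX(U)$.

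\emph{Universality.} Choose $V$ such that $\hG\to\mathrm{GL}(V)$ is a closed immersion. Then $\hg$ is a direct summand of $\End(V)$ as a $\Z$-module. Put $Y=(\Pi/\Z)\ot\End(V)$. Any $a'\in\fX(K)$ gives a map $K\to Y$. Iterating the coproduct gives
\[
\varphi_{a'}\colon K\to\prod_{n\ge0}Y^{\ot n}=\bigoplus_{n\ge0}Y^{\ot n},
\]
where the equality holds because $Y^{\ot n}$ has twists $\le-n$. The map $\gr\varphi_a$ is split injective, as one sees by projecting to $\End(V)^{\ot n}$ in twist $-n$. So the cofiber of $\varphi_a$ is flat.

By the graded case, $\gr\varphi_{a'}$ factors through $\gr\varphi_a$. By Lemma~\ref{flat}, the map from $K$ to the cofiber is zero, and $\varphi_{a'}$ lifts to a map $K\to U$. The same lemma shows that the lift is a map of coalgebras, that it pulls $a$ back to $a'$, and that it is unique with these properties.
\end{proof}

\subsection{The derived equivalence}
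The functor $\BarC$ has a right adjoint $\Cobar$ \cite[\S5.2.2]{Lur}. We call an augmented algebra $A$ \emph{connected} if its augmentation ideal $\overline A$ has twists $\le-1$. The unit $A\to\Cobar\BarC(A)$ is the map to the totalization of the Amitsur complex of $A\to\Z$. Its fiber is the limit of the objects $\overline A^{\ot_Am}$. For connected $A$ these have twists $\le-m$, so the limit is zero. Hence
\begin{equation}\label{koszul}
\BarC\text{ is fully faithful on connected algebras.}
\end{equation}
In particular $\BarC$ is a monoidal equivalence from the full subcategory $\cK$ of augmented algebras $C^{\ot n}$, $n\geq 0$, to the ordinary category of coalgebras $U^{\ot n}$.

\begin{definition}
The bialgebra $\Dist(\Omega\fX)$ in $\cR$ is the cobar construction of the coalgebra which represents $\fX$, with the coproduct induced by the diagonal of $\fX$. Its dual is denoted by $\cO(\Omega\fX)$. For $\cC$ as in \S\ref{sect.base}, we let $\Coh(\Omega\fX/\hG;\cC)$ be the thick subcategory of $\Dist(\Omega\fX)$-comodules in $\cR(\cC)$ generated by the trivial comodules $V\ot M$ with $M\in\cC$. It is monoidal under the tensor product of comodules.
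\end{definition}

This definition only involves $\hG$ and $\Pi$. By Theorem~\ref{X.rep} and \eqref{koszul}, we have $\Dist(\Omega\fX)\simeq C$ as augmented algebras. It remains to compare the full structures.

\begin{proposition}\label{coherence}
The lax monoidal $\cT$-linear comonads $\Phi\Phi^R$ and $\Dist(\Omega\fX)\ot-$ on $\cR$ are isomorphic, compatibly with their coaugmentations.
\end{proposition}
\begin{proof}
Let $\cL$ be the category of $\cT$-linear lax monoidal endofunctors $\mathsf T$ of $\cR$, equipped with a factorization $\id\to\mathsf T\to\id$ of the identity. It is monoidal under composition. Since $\id=\Phi\cS$ is a comodule over $\Phi\Phi^R$, this comonad is coaugmented. So it is a coalgebra in $\cL$. There is a monoidal functor
\[
\Theta\colon\cK\to\cL,\qquad A\mapsto A\ot-.
\]
We claim that $\Theta$ is fully faithful and that $\Phi\Phi^R\simeq\Theta(C)$ as objects of $\cL$.

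Granting this, the comonad comes from a coalgebra structure on $C$ in $\cK$. Under $\BarC$, this is a counital coproduct on $U$ which is a map of coalgebras, in an ordinary category. By the Eckmann--Hilton argument it is the given coproduct of $U$. This proves the proposition.

We now prove the claim. By rigidity, $\cT$-linear endofunctors of $\cR$ are objects of $\cR\ot_\cT\cR$. Day convolution corresponds to the tensor product, so lax monoidal functors correspond to algebras. The identity corresponds to $\cO(\hG)$ with the two translation actions. Let $\cZ$ be the monoidal category of $\cO(\hG)$-bimodules in $\cR\ot_\cT\cR$. Then $\cL$ is the category of augmented algebras in $\cZ$, by \cite[Cor.~3.4.1.7, Thm.~4.4.1.28]{Lur}.

The category of $\cO(\hG)$-modules in $\cR\ot_\cT\cR$ is $\cR$. Regarding modules as bimodules gives a monoidal functor $\zeta\colon\cR\to\cZ$, which induces $\Theta$. Evaluation of endofunctors at the unit is a monoidal retraction $\cZ\to\cR$. Both functors preserve colimits, hence commute with $\BarC$. Call a bimodule flat if it is flat in $\cR\ot_\cT\cR$. By Lemma~\ref{flat} for $\hG\times\hG$, flat bimodules form an ordinary category. So $\zeta$ is fully faithful on flat objects, and a flat bimodule lies in its image if the two actions agree on $\gr$. The proof of \eqref{koszul} applies in $\cZ$ as well. Thus $\Theta$ is fully faithful.

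Let $\widetilde C$ be the augmented algebra in $\cZ$ given by $\Phi\Phi^R$. The retraction sends it to $C$. So the module underlying $\BarC(\widetilde C)$ is the flat object $\cO(\hG)\ot U$. By \eqref{half.braiding}, the two actions of $\cO(\hG)$ agree on $\gr_{-1}\BarC(\widetilde C)=H^1(\gr_{-1}\widetilde C)$. The coproduct embeds the other graded pieces into tensor powers of this one, so the actions agree on all of $\gr$. Hence the coalgebra $\BarC(\widetilde C)$ lies in the image of $\zeta$. Applying the retraction, we find
\[
\BarC(\widetilde C)\simeq\zeta(U)\simeq\BarC(\zeta C).
\]
By \eqref{koszul} we get $\widetilde C\simeq\zeta C$, as claimed.
\end{proof}

\begin{theorem}\label{derived}
For every presentably symmetric monoidal $\cT$-algebra $\cC$, the Whittaker functor induces a monoidal equivalence
\[
\cD(\cC)^\bd\simeq\Coh(\Omega\fX/\hG;\cC),\qquad\cS(V)\ot M\mapsto V\ot M.
\]
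For $\cC=\DM(S)$ with $S$ Noetherian of finite dimension, the left hand side is $\DM(\Hk_S)^\bd$.
\end{theorem}
\begin{proof}
Comodules over a lax monoidal comonad form a monoidal category, and the comparison functor of a monoidal left adjoint is monoidal. This is the existence of Eilenberg--Moore objects for oplax monoidal monads \cite{Hei}, applied to opposite categories. By Proposition~\ref{coherence}, we obtain a monoidal functor from $\cD(\cC)$ to $\Dist(\Omega\fX)$-comodules which sends $\cS(V)\ot M$ to the trivial comodule $V\ot M$. It is fully faithful on $\cD(\cC)^\bd$ by Proposition~\ref{descent}. These objects generate the two thick subcategories, so we get the equivalence. The last claim is Lemma~\ref{base.change}.
\end{proof}

\begin{example}
With rational coefficients we have $\Pi=\Sym(\Q(-1))$. The embedding $\varphi_a$ then splits the filtration on $U$, so $\fX$ becomes the completion of $\hg(-1)$, as one expects from \cite{BF}. This fails integrally. For $G=\Gm$, the functor $\Phi$ forgets the equivariance and $C=E$. By \eqref{steinberg} this is not an exterior algebra.
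\end{example}

\section{Abelian Satake categories}\label{sect.abelian}

In this final section we pass to hearts and prove Theorem C.

\begin{notation}
Let $\cC$ be as in \S\ref{sect.base}, with an accessible $t$-structure compatible with filtered colimits. We assume that $\cC^{\le0}$ contains the unit and is stable under tensor products. We also assume that $M\mapsto M(1)[a]$ is $t$-exact, where $a\in\{0,1\}$.
\end{notation}

An example with $a=0$ is the motivic $t$-structure on $\DTM(S)$, for $S$ satisfying the Beilinson--Soul\'e vanishing. An example with $a=1$ is the homotopy $t$-structure on $\DM(S)$ for any $S$. It is generated by the motives $\M(Y)\{n\}$ with $Y$ smooth over $S$ and $n\in\Z$.

The \emph{perverse $t$-structure} on $\cD(\cC)$ is generated by the $P_\la\ot M$ with $M\in\cC^{\le0}$. Thus $\cF$ lies in degrees $\ge0$ if and only if all $\cF^!_\la$ do. On objects with bounded support it is the $t$-structure glued from the strata. We equip $\cR(\cC)$ with the $t$-structure generated by the $V\ot M$ with $M\in\cC^{\le0}$.

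\begin{lemma}\label{exact}
The heart of $\cR(\cC)$ is the category $\Rep_{\hG}(\cC^\heartsuit)$ of $\cO(\hG)$-comodules in $\cC^\heartsuit$. Convolution is right $t$-exact. The functor $\Phi\colon\cD(\cC)\to\cR(\cC)$ is $t$-exact, and it is faithful on the heart.
\end{lemma}
\begin{proof}
The functors $M\mapsto V\ot M$ are $t$-exact, since $\RHom_{\hG}(V',V)$ is a complex of free modules in degrees $\ge0$. Tensoring with a lattice, or with a filtered colimit of lattices, is $t$-exact on $\cR(\cC)$. The forgetful functor to $\cC$ is right $t$-exact. It is also left $t$-exact, as it sends $X$ to the invariants of $\cO(\hG)\ot X$. It is faithful on the heart, because there $X\to\cO(\hG)\ot X$ is a monomorphism. The first claim follows from the Barr--Beck theorem.

By Proposition~\ref{estimate} we have $P_\la\in\lan\cS\ran_0^+$ and $\cS(V)\in\lan\Delta\ran^+_0$. So $\cD(\cC)^{\le0}$ is also generated by the $\cS(V)\ot M$ with $M\in\cC^{\le0}$. Hence $\star$ and $\Phi$ are right $t$-exact.

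An object $\cF$ in degrees $\ge0$ is the filtered colimit of the objects $i_*i^!\cF$, where $i$ runs over the inclusions of finite unions of Schubert schemes. By localization and Lemma~\ref{group.motive} iii), each of these is an iterated extension of objects $\nabla_\la\ot M$ with $M\in\cC^{\ge0}$. As $\nabla_\la\in\lan\cS\ran_0^-$, we see that $\Phi$ is left $t$-exact. If $\cF\ne0$ lies in the heart, then one of its subobjects $H^0(i_*i^!\cF)$ is nonzero. This subobject is not killed by $\Phi$, by Proposition~\ref{descent}.
\end{proof}

\begin{theorem}\label{hearts}
Equip $\cD(\cC)^\heartsuit$ with the product $H^0(-\star-)$.
\begin{enumerate}
\item If $a=0$, then $\Phi$ is a monoidal equivalence $\cD(\cC)^\heartsuit\simeq\Rep_{\hG}(\cC^\heartsuit)$.
\item If $a=1$, then $\Phi$ induces a monoidal equivalence between $\cD(\cC)^\heartsuit$ and the category of objects $X\in\Rep_{\hG}(\cC^\heartsuit)$ with an equivariant map $I\ot X\to X\{-1\}$ satisfying \eqref{relations}. Here $\hG$ acts on $I$ by conjugation, and the tensor product is given by \eqref{coproduct}.
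\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{exact} and the Barr--Beck theorem, the heart is monoidally equivalent to the category of comodules over $X\mapsto H^0(C\ot X)$. By Theorem~\ref{graded}, $C\ot X$ is an iterated extension of the objects $\Lambda^n\hg\ot X\{-n\}$. For $a=0$ the $n$-th of these lies in degree $n$, which gives i).

Let $a=1$. Then $C\ot-$ is $t$-exact. By \eqref{vanishing}, the object of $\cT$ underlying $C$ is isomorphic to $\bigoplus_n\Lambda^n\hg\{-n\}$. Consider
\[
R=\bigoplus_nH^{n,n},\qquad A=\bigoplus_n\Hom_\cT(C,\Z\{n\}).
\]
Then $A$ is a graded bialgebra with a $\hG$-action, which is free over the graded commutative ring $R$. We have $A/R_{>0}A=\Lambda\hg^*$ with $\hg^*$ in degree $-1$. A $C$-comodule in the heart is the same as an equivariant $A$-module. So we have to show that $A$ is presented over $R$ by \eqref{relations} and \eqref{coproduct}.

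\emph{Generators.} The matrix coefficients of the $u_V$, composed with the inversion of $\hG$, define an equivariant map
\[
\phi\colon\cO(\hG)\to\Hom_\cT(C,E)=A_0\oplus A_{-1}\ell.
\]
By the properties of $u_V$ stated after \eqref{universal}, it is compatible with products and coproducts. As $\beta$ is the identity at $x=1$, we have $\phi(f)=\partial_f\ell$ for $f\in I$, with $\partial_f\in A_{-1}$. Now \eqref{steinberg} gives the second relation in \eqref{relations} and the formula \eqref{coproduct}. By Theorem~\ref{graded}, the class of $\partial_f$ modulo $R_{>0}A$ is, up to sign, the class of $f$ in $I/I^2=\hg^*$.

\emph{The relation $\partial_f^2=0$.} Let $J\subset A$ be the ideal generated by all $\partial_f^2$. It contains all $\partial_f\partial_g+\partial_g\partial_f$. Suppose that $J\subset R_{\ge m}A$, which is true for $m=0$. We square \eqref{coproduct} and use $2\varepsilon=0$. This shows that $\partial_f^2$ is primitive modulo $\varepsilon(J\ot A+A\ot J)$. So its class in $R_m\ot\Lambda^{m+2}\hg^*$ is primitive. It is then zero, because the coproduct $\Lambda^{m+2}\hg^*\to\hg^*\ot\Lambda^{m+1}\hg^*$ is split injective. Thus $J\subset R_{\ge m+1}A$. By induction $J=0$.

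\emph{There are no further relations.} Let $A'$ be the graded $R$-algebra with generators $\partial_f$ of degree $-1$, additive in $f$, and with relations \eqref{relations}. As $\cO(\hG)$ is finitely generated, $A'$ is a quotient of an exterior algebra on finitely many generators. We have $A'/R_{>0}A'=\Lambda(I/I^2)$. By the graded Nakayama lemma, $A'$ is spanned over $R$ by $2^r$ monomials which lift a basis of this quotient. They map to a basis of $A$. Hence $A'\simeq A$.
\end{proof}

\end{document}
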